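# $q$-Gaussian Algebras below the Hilbert–Schmidt Threshold: Independent-Score Factorization and Its Implications for the Isomorphism Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

The $q$-Gaussian algebras of Bożejko and Speicher deform Voiculescu's free semicircular system by giving every crossing a weight $q\in(-1,1)$. A long-standing question asks when the von Neumann algebra generated by $d$ such variables is the free group factor $L(\mathbb F_d)$. Guionnet and Shlyakhtenko (*Inventiones Mathematicae* 2014) proved that it is when $|q|$ lies below a small constant depending on $d$. Their perturbative argument stops well short of the condition $q^2d<1$, under which the deformation is governed by a Hilbert–Schmidt operator.

We settle the problem throughout this regime. Whenever $q^2d<1$, the $q$-Gaussian C\*-algebra is isomorphic to the free semicircular one, and its weak closure is $L(\mathbb F_d)$. Our starting point is Segev's (2026) representation of Mallows choice probabilities by independent logistic scores. Lifted to the group algebra of the symmetric group, it shows that a word in the $q$-Fock space can be cut anywhere while changing its norm by only a bounded factor. This estimate lets us construct an explicit velocity field for the $q$-Gaussian law, prove that it is square-summable exactly when $q^2d<1$, and integrate it to a flow of isomorphisms. The range $q^2d\ge1$ is not decided here.

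## 1 Introduction

Bożejko and Speicher (1991) constructed noncommutative Gaussian variables that interpolate between the fermionic, free, and classical ones as $q$ moves from $-1$ through $0$ to $1$. The algebras they generate (Bożejko et al., 1997) have turned out to resemble free group factors closely. With finitely many generators, at least two, they are factors (Ricard, 2005), non-injective (Nou, 2004), and strongly solid (Avsec, 2011). Their C\*-counterparts have strict comparison and stable rank one (Klisse and Pagliero, 2026). The isomorphism problem asks whether these similarities come from an actual isomorphism with the case $q=0$.

**Rankings and Fock spaces.** The inner product behind this construction gives a permutation with $k$ inversions the weight $q^k$. For $q>0$, this is the unnormalized Mallows distribution on rankings. While studying assortment optimization, Segev (2026) found that Mallows choices are reproduced exactly by independent logistic scores, although full Mallows rankings are not. His proof sorts rankings by the set of alternatives that precede a given one, and recognizes the resulting sum over subsets as the expansion of a product. We carry this idea from probabilities to operators.

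**Outline.** Section 1.1 defines the algebras. Section 1.2 reviews earlier work and the questions it leaves, and Section 1.3 states our results.

### 1.1 The $q$-Gaussian algebras

**The Fock space.** Let $H=\mathbb R^d$, with orthonormal basis $e_1,\dots,e_d$, and let $\mathcal T=\bigoplus_{n\ge0}H^{\otimes n}$ be the algebraic tensor space, with vacuum $\Omega$. We work over the reals and complexify only when forming operator algebras. A permutation $\pi\in S_n$ acts on $H^{\otimes n}$ by moving the letter in position $j$ to position $\pi(j)$. The operator
$$P_n=\sum_{\pi\in S_n}q^{\mathrm{inv}(\pi)}\pi$$
is positive definite for $|q|<1$ (Bożejko and Speicher, 1991). Let $\mathcal H_n$ be $H^{\otimes n}$ with the inner product $\langle\xi,\eta\rangle_q=\langle\xi,P_n\eta\rangle$, and let $\mathcal F_q=\bigoplus_n\mathcal H_n$.

**The algebras.** The creation operators $\ell_j\xi=e_j\otimes\xi$ are bounded on $\mathcal F_q$, and the $q$-Gaussian variables are $X_j=\ell_j+\ell_j^*$. They generate a unital C\*-algebra $A_q(d)$ and a von Neumann algebra $\Gamma_q(d)$. For $q=0$ they form a free semicircular system, and $\Gamma_0(d)\cong L(\mathbb F_d)$ (Voiculescu et al., 1992).

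Let $\mathcal P=\mathbb R\langle x_1,\dots,x_d\rangle$, with the involution that reverses words. The law $\tau_q(p)=\langle\Omega,p(X)\Omega\rangle_q$ is a trace. On a word $p$,
$$\tau_q(p)=\sum_\pi q^{\mathrm{cr}(\pi)},\tag{1}$$
where $\pi$ ranges over the pairings of positions that join equal letters, and $\mathrm{cr}(\pi)$ counts crossings.

**Wick polynomials.** The map $p\mapsto p(X)\Omega$ is a bijection from $\mathcal P$ onto $\mathcal T$, whose inverse we denote by $W$. We thus regard $\mathcal F_q$ as the completion of $\mathcal P$ under $\langle p,p'\rangle_q=\tau_q(p^*p')$. The map $W$ depends polynomially on $q$, and it commutes with reversal and with orthogonal changes of variables.

We use the following product formula (Effros and Popa, 2003). For words $\xi_1,\dots,\xi_h$ in the letters $e_j$,
$$W(\xi_1)\cdots W(\xi_h)=\sum_\pi q^{\mathrm{cr}(\pi)}W(\xi_\pi).\tag{2}$$
Here $\pi$ ranges over the partial pairings of the concatenated word in which every pair joins equal letters from different factors. The word $\xi_\pi$ consists of the unpaired letters. The number $\mathrm{cr}(\pi)$ counts crossings between pairs, plus, for each pair, the unpaired letters between its endpoints.

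**Additional notation.** We write $w_n$ for the reversal of the first $n$ positions, and $\sigma_j$ for the transposition of $j$ and $j+1$. The cycle $\gamma_j=\sigma_1\cdots\sigma_{j-1}$ moves position $j$ to the front, with $\gamma_1=1$. On words,
$$\partial_jp=\sum_{p=ux_jv}u\otimes v,\qquad \mathcal D_jp=\sum_{p=ux_jv}vu,\qquad (u\otimes v)\#z=uzv.$$

### 1.2 Known results and open questions

**Infinitely many variables.** For $d=\infty$ and $q\ne0$, the algebras differ from the free ones, both as C\*-algebras (Borst et al., 2023) and as von Neumann algebras (Caspers, 2023). Ding and Yang (2026) give further non-isomorphism results in this setting.

**Free transport.** Guionnet and Shlyakhtenko (2014) proved that for each finite $d$ there is $q_0(d)>0$ such that $A_q(d)\cong A_0(d)$ and $\Gamma_q(d)\cong\Gamma_0(d)$ whenever $|q|<q_0(d)$. They use estimates of Dabrowski (2014) and a fixed-point iteration on absolutely convergent power series. Such norms charge for all $d^n$ words of length $n$, so the argument needs $|q|d$ to be small. Nelson (2015) and Nelson and Zeng (2016) extended it to related deformations, again for small parameters. To our knowledge, these remain the best isomorphism results.

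**The Hilbert–Schmidt regime.** The operator $\Xi_q$ that multiplies $\mathcal H_n$ by $q^n$ is Hilbert–Schmidt exactly when $q^2d<1$. Shlyakhtenko (2004) used this operator and this condition to estimate free entropy dimension. Two later results hold for all $|q|<1$. Miyagawa and Speicher (2023) constructed conjugate variables, and Kuzmin (2023) identified the larger algebra $C^*(\ell_1,\dots,\ell_d)$ with the Cuntz–Toeplitz algebra. Neither determines $A_q(d)$ or $\Gamma_q(d)$.

**Main open questions.** This leaves three related questions.

- *Isomorphism in the whole Hilbert–Schmidt regime?* Is $\Gamma_q(d)$ a free group factor whenever $q^2d<1$?
- *Transport without power series?* Can $\tau_0$ be transported to $\tau_q$ using only Hilbert-space estimates, with no convexity or further smallness assumption?
- *Cutting words at bounded cost?* Bożejko (1998, 1999) proved that $P_{a+b}\le C\,P_a\otimes P_b$ and $P_{1+b}\ge c\,P_1\otimes P_b$. Iterating the second bound loses a factor exponential in $\min\{a,b\}$. Is there a lower bound that is uniform in $a$ and $b$?

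### 1.3 Main results and technical highlights

We answer all three questions positively.

**Theorem 1.1.** *Suppose that $q^2d<1$. There is a unitary $\mathcal U:\mathcal F_0\to\mathcal F_q$ with $\mathcal U\Omega=\Omega$ and $\mathcal U A_0(d)\,\mathcal U^*=A_q(d)$. In particular, $A_q(d)\cong A_0(d)$ and $\Gamma_q(d)\cong L(\mathbb F_d)$.*

With two generators, for example, this covers all $|q|<1/\sqrt2$.

**Technical overview.** We move $q$ continuously and transport the law along a vector field, a strategy used in free probability by Dabrowski et al. (2021) and Jekel et al. (2022). In the spirit of DiPerna and Lions (1989), we solve the linear transport equation instead of the nonlinear equation for the generators. Section 2 states the two ingredients and derives Theorem 1.1 from them.

**Milestone I: Cutting words through independent scores.** The ratio between $P_{a+b}$ and $P_a\otimes P_b$ is a weighted sum over the sets that can occupy the top $a$ positions of a ranking. When the cut is placed at a threshold for independent logistic scores, these sums combine into a product with one two-term factor per letter. Each factor is inverted by a geometric series. Section 3 deduces a uniform bound for every fixed cut.

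**Milestone II: A velocity field for the $q$-Gaussian law.** The same product gives an explicit vector field that reproduces $\partial_q\tau_q$. Section 4 uses the cut estimate to find the size of this field up to constants. It also shows that the degree-raising part of the associated derivation grows only linearly with the degree, which is the rate needed to integrate it.

## 2 Isomorphism Theorem: Technical Overview

Throughout, we fix $r\in(0,1)$ and assume $|q|\le r$. The letter $C$ denotes constants that depend only on $r$ and $d$.

### 2.1 Milestone I: Cutting words through independent scores

The following estimate is proved in Section 3.

**Theorem 2.1.** *There is $\kappa=\kappa(r) \ge 1$ such that, for all $a,b\ge0$,*
$$\kappa^{-1}P_a\otimes P_b\le P_{a+b}\le\kappa\,P_a\otimes P_b.$$

Thus concatenation $\mathcal H_a\otimes\mathcal H_b\to\mathcal H_{a+b}$ and its inverse both have norm at most $\kappa^{1/2}$.

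**Smooth vectors.** For $u=(u_n)\in\mathcal F_q$ and an integer $t\ge0$, set $\|u\|_t^2=\sum_n(1+n)^{2t}\|u_n\|^2$. Let $\mathcal S_q$ be the Fréchet space on which all these norms are finite. The next claim is a form of the Haagerup-type inequality of Bożejko (1999), and we include its proof in Section 4.1.

**Claim 2.2.** *The product of polynomials extends to $\mathcal S_q$, with $\|uv\|_t\le C\|u\|_{t+2}\|v\|_{t+2}$. Left multiplication by $u\in\mathcal S_q$ is the operator $\sum_nW(u_n)(X)$, and this series converges in the norm of $A_q(d)$.*

### 2.2 Milestone II: A velocity field for the $q$-Gaussian law

The next result holds for every $r<1$ and is proved in Section 4.3.

**Theorem 2.3.** *There are reversal-invariant vectors $V_{j,m}\in\mathcal H_{2m+1}$, for $1\le j\le d$ and $m\ge1$, depending smoothly on $q$, such that every $p\in\mathcal P$ satisfies*
$$\partial_q\tau_q(p)=\sum_{j,m}\tau_q\big(W(V_{j,m})\,\mathcal D_jp\big).\tag{3}$$
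*Only finitely many terms of this sum are nonzero. Moreover,*
$$C^{-1}|q|^{m-1}d^{m/2}\le\|V_{j,m}\|\le C|q|^{m-1}d^{m/2}.\tag{4}$$

By (4), the series $V_j=\sum_mW(V_{j,m})$ converges in $\mathcal F_q$ if and only if $q^2d<1$.

**The derivation.** For the rest of this section, assume that $\lambda=r\sqrt d<1$. Then $V_j$ is a self-adjoint element of $\mathcal S_q$, and
$$\delta_qp=\sum_j\partial_jp\,\#\,V_j$$
defines a derivation $\mathcal P\to\mathcal S_q$ that commutes with the involution. Since $\tau_q$ is a trace, (3) becomes
$$\tau_q(\delta_qp)=\partial_q\tau_q(p).\tag{5}$$
We need to bound only the part of $\delta_q$ that raises the degree. This is done in Section 4.4.

**Lemma 2.4.** *For $\xi\in\mathcal H_n$ and $k\ge1$, the component of $\delta_qW(\xi)$ in $\mathcal H_{n+k}$ has norm at most $Cn\lambda^{k/4}\|\xi\|$.*

### 2.3 Final construction and proof of Theorem 1.1

**A common Hilbert space.** Define an isometry $E_q$ of $\mathcal F_q$ onto $\mathcal F_0$ by
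$$E_qW(\xi)=O_n(q)P_n^{1/2}\xi\qquad(\xi\in H^{\otimes n}),$$
where the orthogonal matrices $O_n(q)$ will be chosen shortly. This map preserves the grading, so it takes $\mathcal S_q$ onto $\mathcal S_0$ and preserves each norm $\|\cdot\|_t$. Let $\dot E_q$ be its derivative in $q$ as a map on the fixed space $\mathcal P$. On $\mathcal T$, define
$$G_q=E_q\delta_qE_q^{-1}-\dot E_qE_q^{-1},$$
and let $G_{n',n}$ be the block of $G_q$ from degree $n$ to degree $n'$. Each block involves only finitely many $V_{j,m}$, so it depends smoothly on $q$.

**Skew-symmetry.** Let $u=E_qp$ and $v=E_qp'$ with $p,p'\in\mathcal P$. Differentiating $\langle E_qp,E_qp'\rangle=\tau_q(p^*p')$ and using (5) gives
$$\langle G_qu,v\rangle+\langle u,G_qv\rangle=\tau_q\big(\delta_q(p^*p')\big)-\partial_q\tau_q(p^*p')=0.$$

Let $G^0_q$ be the operator obtained with $O_n\equiv1$. For a general choice $O=\bigoplus_nO_n$, we have $G_q=OG_q^0O^{-1}-\dot OO^{-1}$. We choose $O_n$ to solve the finite-dimensional equation $\dot O_n=O_nG^0_{n,n}$ with $O_n(0)=1$. The solution is orthogonal because $G^0_{n,n}$ is skew-symmetric, and it makes the diagonal blocks of $G_q$ vanish.

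The term $\dot E_qE_q^{-1}$ never raises the degree. Lemma 2.4 therefore yields
$$G_{n,n}=0,\qquad G_{n,n+k}=-G_{n+k,n}^*,\qquad\|G_{n+k,n}\|\le Cn\lambda^{k/4}\quad(k\ge1).\tag{6}$$

**The flow.** The following claim is proved in Appendix A.2 by a standard energy estimate.

**Claim 2.5.** *The operators $G_q$ extend to an equicontinuous family on $\mathcal S_0$, and $G_qu$ is jointly continuous in $(q,u)$. For any initial parameter in $[-r,r]$ and any initial value in $\mathcal S_0$, the equation $\dot u=-G_qu$ has a unique $C^1$ solution $[-r,r]\to\mathcal S_0$. Its norm in $\mathcal F_0$ is constant.*

Consequently, $U_q:u(0)\mapsto u(q)$ is a linear isometric bijection of $\mathcal S_0$.

**Multiplicativity.** Transfer the product of $\mathcal S_q$ to $\mathcal S_0$ by setting $u*_qv=E_q\big((E_q^{-1}u)(E_q^{-1}v)\big)$. For fixed $u,v\in\mathcal T$ and $B=\dot E_qE_q^{-1}$, differentiation gives
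$$\partial_q(u*_qv)=B(u*_qv)-(Bu)*_qv-u*_q(Bv).$$
Since $B+G_q=E_q\delta_qE_q^{-1}$ is a derivation for $*_q$, this equals
$$\partial_q(u*_qv)=-G_q(u*_qv)+(G_qu)*_qv+u*_q(G_qv).\tag{7}$$

By Claims 2.2 and 2.5, both $*_q$ and the right side of (7) are equicontinuous families of bilinear maps on $\mathcal S_0$. They are continuous in $q$ for $u,v\in\mathcal T$, and hence for all $u,v\in\mathcal S_0$. The integrated form of (7) thus extends by density to $\mathcal S_0$, and so does (7) itself.

If $u(q)$ and $v(q)$ solve $\dot u=-G_qu$, the chain rule and (7) now give
$$\frac{d}{dq}\big(u(q)*_qv(q)\big)=-G_q\big(u(q)*_qv(q)\big).$$
By uniqueness, $U_q(u*_0v)=(U_qu)*_q(U_qv)$.

**Conclusion.** The map $\mathcal U=E_q^{-1}U_qE_0$ is an isometric algebra isomorphism from $\mathcal S_0$ onto $\mathcal S_q$. It preserves the unit $\Omega$, and it extends to a unitary between the complexified Fock spaces. This unitary conjugates left multiplication by $u$ to left multiplication by $\mathcal Uu$. By Claim 2.2, these two families of operators span dense subspaces of $A_0(d)$ and $A_q(d)$. Hence $\mathcal UA_0(d)\,\mathcal U^*=A_q(d)$, and the same holds for the weak closures. Since $r<d^{-1/2}$ was arbitrary, Theorem 1.1 follows. ∎

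## 3 Uniform Cut Estimates

This section proves Theorem 2.1. We work in the group algebra $\mathbb R[S_n]$ with the norm $\|\sum_\pi c_\pi\pi\|_1=\sum_\pi|c_\pi|$. This norm is submultiplicative and dominates the operator norm on $H^{\otimes n}$ with its usual inner product.

### 3.1 Decomposing by the top set

For $B\subseteq\{1,\dots,n\}$ with $|B|=s$, let $\pi_B$ move the positions in $B$ to the front while keeping the order within $B$ and within its complement. Then $\mathrm{inv}(\pi_B)=\sum_{j\in B}j-\binom{s+1}2$. Define
$$R_{s,n-s}=\sum_{|B|=s}q^{\mathrm{inv}(\pi_B)}\pi_B.$$
Every permutation factors uniquely as $\pi'\pi_B$ with $\pi'\in S_s\times S_{n-s}$ and $|B|=s$, and inversions add in this factorization. Therefore
$$P_n=(P_s\otimes P_{n-s})\,R_{s,n-s}.\tag{8}$$

### 3.2 The independent-score factorization

In Segev's representation, the alternative of modal rank $j$ receives an independent score that exceeds a threshold $k$ with probability $q^{k+j}/(1+q^{k+j})$. With $z=q^{k+1}$, the alternatives above the threshold form the set $B$ with probability proportional to $\prod_{j\in B}zq^{j-1}$. Given $|B|$, this is the Mallows law of the top set.

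We keep these independent decisions, and let each successful alternative move to the front when its turn comes. Algebraically, the result is a noncommutative $q$-binomial theorem, of the kind studied by Duchamp et al. (1997).

**Lemma 3.1.** *For all real $q,y,z$,*
$$(y+zq^{n-1}\gamma_n)\cdots(y+zq\gamma_2)(y+z\gamma_1)=\sum_{s=0}^ny^{n-s}z^sq^{\binom s2}\,w_sR_{s,n-s}.\tag{9}$$

*Proof.* Expand the product, and consider the term that takes the second summand at the indices $B=\{j_1<\dots<j_s\}$. Its permutation $\gamma_{j_s}\cdots\gamma_{j_1}$ brings the letters of $B$ to the front in reverse order, so it equals $w_s\pi_B$. Its exponent of $q$ is $\sum_{j\in B}(j-1)=\mathrm{inv}(\pi_B)+\binom s2$. ∎

### 3.3 Returning to a fixed cut: Proof of Theorem 2.1

We will show that $\|R_{a,n-a}\|_1$ and $\|R_{a,n-a}^{-1}\|_1$ are bounded in terms of $r$ alone. The case $q=0$ is trivial. The isometric automorphism $\pi\mapsto\mathrm{sgn}(\pi)\pi$ exchanges $q$ and $-q$, so we may assume $0<q\le r$.

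Write $R_s=R_{s,n-s}$, $P^{(s)}=P_s\otimes P_{n-s}$, and $L=\prod_{k\ge1}\frac{1+r^k}{1-r^k}$. The norm $\|R_a\|_1$ is a Gaussian binomial coefficient, so it is at most $\prod_{k\ge1}(1-q^k)^{-1}\le L$. For the inverse, we begin with a bound that deteriorates as the cut moves. It follows from an identity of Zagier (1992), as shown in Appendix A.1.

**Claim 3.2.** *Each $P^{(s)}$ is invertible in $\mathbb R[S_n]$, and $\|(P^{(s)})^{-1}P^{(a)}\|_1\le L^{|s-a|}$.*

**Placing the threshold.** Apply (9) with $y=1$ and $z=q^{1/2-a}$, which puts the threshold halfway between ranks $a$ and $a+1$. Multiplying by $q^{a^2/2}$ gives
$$D:=q^{a^2/2}\prod_{j=n}^{1}\big(1+q^{j-a-1/2}\gamma_j\big)=\sum_{s=0}^nq^{(s-a)^2/2}\,w_sR_s.\tag{10}$$

**Inverting the factors.** For a permutation $\gamma$ and a positive $\alpha\ne1$, a geometric series in $\alpha\gamma$ or in $(\alpha\gamma)^{-1}$ gives $\|(1+\alpha\gamma)^{-1}\|_1\le|1-\alpha|^{-1}$. For $j\le a$,
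$$|1-q^{j-a-1/2}|=q^{j-a-1/2}\,(1-q^{a-j+1/2}),$$
and $\prod_{j\le a}q^{j-a-1/2}=q^{-a^2/2}$. This cancels the prefactor in (10), leaving
$$\|D^{-1}\|_1\le M:=\prod_{i\ge0}(1-r^{i+1/2})^{-2}.$$

**Removing the randomness of the cut.** By (8), $R_sR_a^{-1}=(P^{(s)})^{-1}P^{(a)}$. Multiplying (10) by $D^{-1}$ on the left and $R_a^{-1}$ on the right, we obtain
$$R_a^{-1}=D^{-1}\sum_{s=0}^nq^{(s-a)^2/2}\,w_s\,(P^{(s)})^{-1}P^{(a)}.$$
The Gaussian weights absorb the exponential loss in Claim 3.2:
$$\|R_a^{-1}\|_1\le M\sum_{i\in\mathbb Z}r^{i^2/2}L^{|i|}<\infty.$$

Let $\kappa$ be the larger of this bound and $L$. The positive operator $(P^{(a)})^{-1/2}P_n(P^{(a)})^{-1/2}$ is similar to $R_a$, so its spectrum lies in $[\kappa^{-1},\kappa]$. This proves Theorem 2.1. ∎

## 4 Bounds for the Velocity Field

Section 4.1 expresses the Wick formula through contraction operators, and Section 4.2 differentiates Wick polynomials. Sections 4.3 and 4.4 then prove Theorem 2.3 and Lemma 2.4.

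### 4.1 Contractions: Proof of Claim 2.2

By (8), the map $R_{a,b}:\mathcal H_{a+b}\to\mathcal H_a\otimes\mathcal H_b$ is the adjoint of concatenation, so its norm is at most $\kappa^{1/2}$. The reversal $w_k$ commutes with $P_k$, and is therefore orthogonal on $\mathcal H_k$.

**Definition.** For $g\in\mathbb R[S_k]$, define
$$\mathsf c[g]:\mathcal H_a\otimes\mathcal H_b\to\mathcal H_{a-k}\otimes\mathcal H_{b-k}$$
as follows. First apply $R_{a-k,k}\otimes R_{k,b-k}$. Then evaluate the two middle blocks by $\alpha\otimes\beta\mapsto\langle w_k\alpha,g\beta\rangle_q$. We set $\mathsf c[g]=0$ when $k>\min\{a,b\}$.

The norm of the middle functional is the Hilbert–Schmidt norm of $g$ on $\mathcal H_k$. Writing $\mathsf c_k$ for $\mathsf c[1]$ with $1\in S_k$, we get
$$\|\mathsf c_k\|,\ \|\mathsf c[w_k]\|\le\kappa\,d^{k/2}.\tag{11}$$

The operator $\mathsf c_k$ sums over all ways of pairing $k$ letters of the first word with $k$ letters of the second, with the weights of (2). The two $R$ operators count unpaired letters under the pairs, and $P_k$ counts crossings between pairs.

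**Two factors.** By (2), $W(\alpha)W(\beta)$ is the sum over $k$ of the concatenations of $\mathsf c_k(\alpha\otimes\beta)$. On an elementary tensor $\alpha\otimes\beta$, the pairing step is a product of two Hilbert–Schmidt operators, so no dimension factor appears. Each term has norm at most $\kappa^{3/2}\|\alpha\|\|\beta\|$.

For $\alpha\in\mathcal H_a$, there are $a+1$ values of $k$, and each shifts the degree by a fixed amount. Hence $\|W(\alpha)(X)\|\le\kappa^{3/2}(a+1)\|\alpha\|$. Similarly,
$$\|uv\|_t\le\kappa^{3/2}\sum_{a,b}(1+a)^{t+1}(1+b)^t\|u_a\|\|v_b\|.$$
Claim 2.2 follows from these two bounds by Cauchy–Schwarz. ∎

**Three factors.** Let $\mathsf C(y)=\sum_ky^k\mathsf c_k$, and use superscripts to indicate the two factors on which a contraction acts. For $\zeta\in H^{\otimes h}$, formula (2) gives
$$W(\alpha)W(\zeta)W(\beta)=\sum_{k_1+k_2\le h}W\Big(\mathsf C^{13}(q^{\,h-k_1-k_2})\;\mathsf c^{12}_{k_1}\,\mathsf c^{23}_{k_2}(\alpha\otimes\zeta\otimes\beta)\Big),\tag{12}$$
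with the three remaining words concatenated.

To check the weights, first remove the pairs between $\zeta$ and $\beta$. Any other pair has at most one endpoint under such a pair, so $\mathsf c^{23}$ counts all crossings that involve the removed pairs. The same reasoning applies next to the pairs between $\alpha$ and $\zeta$. Finally, each pair between $\alpha$ and $\beta$ passes over all $h-k_1-k_2$ unpaired letters of $\zeta$.

### 4.2 Differentiating Wick polynomials

**Composing contractions.** For $g\in\mathbb R[S_k]$ and $g'\in\mathbb R[S_l]$, we claim that
$$\mathsf c[g']\,\mathsf c[g]=\mathsf c\big[(g\otimes g')R_{k,l}\big].\tag{13}$$
By (8),
$$(1\otimes R_{l,b-k-l})R_{k,b-k}=(R_{k,l}\otimes1)R_{k+l,b-k-l},$$
since both sides equal $(P_k\otimes P_l\otimes P_{b-k-l})^{-1}P_b$. The mirror identity holds for the left word. Thus the left side of (13) splits off blocks $\alpha,\beta$ of length $k+l$ and evaluates them by
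$$\big\langle w_{k+l}R_{l,k}\alpha,\ (g\otimes g')R_{k,l}\beta\big\rangle_{\mathcal H_k\otimes\mathcal H_l}.$$
We have $w_{k+l}R_{l,k}=R_{k,l}w_{k+l}$, and $R_{k,l}$ is the adjoint of concatenation. The last expression therefore equals $\langle w_{k+l}\alpha,(g\otimes g')R_{k,l}\beta\rangle_q$, which proves (13).

**A second use of the factorization.** Define
$$\widetilde{\mathsf C}=\sum_{k\ge0}(-1)^kq^{k(k+1)/2}\,\mathsf c[w_k].$$
By (13) and Lemma 3.1 with $z=-q$,
$$\mathsf C(y)\,\widetilde{\mathsf C}=1+\sum_{m\ge1}\mathsf c\big[(y-q^m\gamma_m)\cdots(y-q^2\gamma_2)(y-q)\big].\tag{14}$$
In particular, $\mathsf C(q)\widetilde{\mathsf C}=1$.

For $\xi\in H^{\otimes n}$ and $a+b=n-1$, let $\xi_{a,j,b}\in H^{\otimes a}\otimes H^{\otimes b}$ be the coefficient of $e_j$ in position $a+1$. Set $\nabla_j\xi=\sum_{a+b=n-1}\xi_{a,j,b}$. The next formula is an operator form of an expansion due to Miyagawa and Speicher (2023).

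**Lemma 4.1.** $\partial_jW(\xi)=(W\otimes W)\big(\widetilde{\mathsf C}\,\nabla_j\xi\big)$.

*Proof.* Adjoin a new letter $e_0$ and a variable $x_0$. Let $\iota$ insert $e_0$ between the two words of an element of $\mathcal T\otimes\mathcal T$. The map $W$ commutes with rotations in the plane of $e_j$ and $e_0$. Differentiating at angle zero gives
$$\partial_jW(\xi)\,\#\,x_0=W(\iota\nabla_j\xi).$$
On the other hand, (12) with $\zeta=e_0$ shows that $(W\otimes W)(\Theta)\,\#\,x_0=W(\iota\,\mathsf C(q)\Theta)$ for every $\Theta\in\mathcal T\otimes\mathcal T$. For $\Theta=\widetilde{\mathsf C}\nabla_j\xi$, the two right sides agree by (14). The lemma follows because $\#\,x_0$ is injective on $\mathcal P\otimes\mathcal P$. ∎

### 4.3 The velocity field: Proof of Theorem 2.3

**Marking one pair.** Define a functional $\phi_y$ on $\mathcal P\otimes\mathcal P$ by letting $\phi_y(W(\alpha)\otimes W(\beta))$ be the scalar component of $\mathsf C(y)(\alpha\otimes\beta)$. This is $y^m\langle w_m\alpha,\beta\rangle_q$ when both tensors have degree $m$, and zero when their degrees differ. At $y=q$, it is the functional associated with $\Xi_q$ in Shlyakhtenko (2004). We use its derivative $\phi'=\partial_y\phi_y|_{y=q}$.

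Expanding two words $u,v$ into Wick polynomials by (2) gives
$$\phi_y(u\otimes v)=\sum_\pi q^{\mathrm{cr}(\pi)}y^{\#\{\text{pairs of }\pi\text{ joining }u\text{ to }v\}},\tag{15}$$
where $\pi$ ranges over the pairings of $uv$ that join equal letters.

Now draw a word $p$ on a circle. The sum $\sum_j\partial_j\mathcal D_jp$ runs over ordered pairs of positions carrying equal letters, and records the two arcs between them. Let $\mathrm{cr}(c)$ be the number of chords that cross a chord $c$. Then (15) yields
$$\sum_j\phi_y(\partial_j\mathcal D_jp)=2\sum_\pi\sum_{c\in\pi}q^{\mathrm{cr}(\pi)-\mathrm{cr}(c)}\,y^{\mathrm{cr}(c)}.$$
Since $\sum_c\mathrm{cr}(c)=2\,\mathrm{cr}(\pi)$, differentiating in $y$ and comparing with (1) gives
$$\sum_j\phi'(\partial_j\mathcal D_jp)=4\,\partial_q\tau_q(p).\tag{16}$$

**Defining the field.** By Lemma 4.1, $\phi_y(\partial_jW(\xi))$ is the scalar component of $\mathsf C(y)\widetilde{\mathsf C}\nabla_j\xi$. By (14), this vanishes when $\xi$ has even degree, and does not depend on $y$ when $\xi$ has degree one. For degree $2m+1\ge3$, only the middle slice contributes.

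At $y=q$ the last factor in (14) vanishes, so the derivative must fall on that factor. Hence
$$\phi'(\partial_jW(\xi))=\mathsf c[g_m]\,\xi_{m,j,m},\qquad g_m=q^{m-1}(1-q^{m-1}\gamma_m)\cdots(1-q\gamma_2),\tag{17}$$
with $g_1=1$. Define $V_{j,m}\in\mathcal H_{2m+1}$ by
$$\langle V_{j,m},\xi\rangle_q=\tfrac14\,\phi'(\partial_jW(\xi))\qquad(\xi\in H^{\otimes(2m+1)}).$$

This vector depends smoothly on $q$. Formula (15) is invariant under reflection, so $V_{j,m}$ is invariant under reversal and $W(V_{j,m})$ is self-adjoint. Consequently, $\sum_m\tau_q(W(V_{j,m})\,p)=\frac14\phi'(\partial_jp)$ for every $p\in\mathcal P$, with finitely many nonzero terms. Together with (16), this proves (3).

**Measuring the field.** By Theorem 2.1, the norms of $\mathcal H_{2m+1}$ and $\mathcal H_m\otimes H\otimes\mathcal H_m$ agree up to a factor of $\kappa$. By (17), $4\|V_{j,m}\|$ therefore agrees up to the same factor with the Hilbert–Schmidt norm of $g_m$ on $\mathcal H_m$.

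For the upper bound, $\gamma_l$ is an isometry from $\mathcal H_{l-1}\otimes H\otimes\mathcal H_{m-l}$ onto $H\otimes\mathcal H_{l-1}\otimes\mathcal H_{m-l}$. By Theorem 2.1, its norm on $\mathcal H_m$ is at most $\kappa^2$. Thus
$$\|g_m\|_{\mathrm{HS}}\le d^{m/2}|q|^{m-1}\prod_{l\ge1}(1+\kappa^2r^l).$$

For the lower bound, the eigenvalues of $\gamma_l$ are roots of unity. The arithmetic–geometric mean inequality for singular values gives
$$\|g_m\|_{\mathrm{HS}}\ge d^{m/2}|\det g_m|^{1/d^m}\ge d^{m/2}|q|^{m-1}\prod_{l\ge1}(1-r^l).$$
This proves (4). ∎

### 4.4 Raising the degree: Proof of Lemma 2.4

Recall that $\lambda=r\sqrt d<1$, and let $\xi\in\mathcal H_n$ be a unit vector.

**Step 1: Cutting the word.** By Theorem 2.1, each of the $n$ slices $\xi_{a,j,b}$ has norm at most $\kappa$ in $\mathcal H_a\otimes\mathcal H_b$. By (11), the $l$-th term of $\widetilde{\mathsf C}$ has norm at most $\kappa\lambda^l$. Lemma 4.1 therefore writes $\partial_jW(\xi)$ as a finite sum of terms $(W\otimes W)(\Theta)$, where each $\Theta$ lies in some $\mathcal H_a\otimes\mathcal H_b$ with $a+b\le n-1$, and
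$$\sum_\Theta\|\Theta\|\le\frac{\kappa^2n}{1-\lambda}.\tag{18}$$

**Step 2: Inserting the field.** Fix one such $\Theta$, put $\zeta=V_{j,m}$, and expand $(W\otimes W)(\Theta)\,\#\,W(\zeta)$ by (12). Consider the term with $k_1$ pairs between the left word and $\zeta$, $k_2$ pairs between $\zeta$ and the right word, and $k_3$ pairs between the outer words. Let $s=2m+1-k_1-k_2$.

The $R$ operators in $\mathsf c^{12}_{k_1}\mathsf c^{23}_{k_2}$ turn $\zeta$ and $\Theta$ into vectors
$$\zeta'\in\mathcal H_{k_1}\otimes\mathcal H_s\otimes\mathcal H_{k_2},\qquad\Theta'\in\mathcal H_{a-k_1}\otimes\mathcal H_{k_1}\otimes\mathcal H_{k_2}\otimes\mathcal H_{b-k_2},$$
of norms at most $\kappa\|\zeta\|$ and $\kappa\|\Theta\|$. Pairing them along $\mathcal H_{k_1}\otimes\mathcal H_{k_2}$ is a product of two Hilbert–Schmidt operators, so the result has norm at most $\|\zeta'\|\|\Theta'\|$.

The remaining contraction costs $\kappa|q|^{sk_3}d^{k_3/2}$ by (11), and the concatenation costs $\kappa$. The whole term thus has norm at most
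$$\kappa^4\big(|q|^s\sqrt d\big)^{k_3}\|V_{j,m}\|\,\|\Theta\|.\tag{19}$$

**Step 3: Keeping the terms that raise the degree.** The term just considered has degree at most $n-1+s$. It can belong to $\mathcal H_{n+k}$ only if $s\ge k+1$. In that case $|q|^s\sqrt d\le\lambda$ and $m\ge k/2$.

For each $m$, there are at most $(2m+2)^2$ choices of $(k_1,k_2)$, and the sum over $k_3$ in (19) is geometric. Also, $\|V_{j,m}\|\le C\lambda^m$ by (4). Summing over $\Theta$ by (18), and then over $j$ and $m$, the component in $\mathcal H_{n+k}$ has norm at most
$$Cn\sum_{m\ge k/2}(2m+2)^2\lambda^m\le C'n\lambda^{k/4}.$$
This proves Lemma 2.4. ∎

## 5 Concluding Remarks

**The role of independence.** Both estimates of Section 4 depend on the uniformity of Theorem 2.1. A loss exponential in the length of the shorter piece would change the rate in (4) and destroy the linear growth in Lemma 2.4. Independent scores supply this uniformity because a random cut factorizes, while its distance from the desired cut has Gaussian tails.

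**Beyond the Hilbert–Schmidt threshold.** The lower bound in (4) shows that our velocity field leaves $\mathcal F_q$ as soon as $q^2d\ge1$. This is a limit of the construction and not a proof of non-isomorphism, since other fields also satisfy (3). We leave open whether $q^2d=1$ is the true boundary for the isomorphism.

**Other deformations.** Mixed $q$-Gaussian and $q$-Araki–Woods algebras are known to agree with their free counterparts for small parameters (Nelson and Zeng, 2016; Nelson, 2015). It would be interesting to extend those results to the corresponding Hilbert–Schmidt regimes. In the non-tracial case, Claim 2.2 would need a substitute.

## A Additional Proofs

### A.1 Proof of Claim 3.2

Let $\theta_k=q^k\gamma_{k+1}$ and $Q_m=R_{1,m-1}=\sum_{k=0}^{m-1}\theta_k$. The braid relations give $\sigma_{j+1}\gamma_m=\gamma_m\sigma_j$ for $1\le j\le m-2$. Hence $\theta_k\theta_{m-1}=q\sigma_1\theta_{m-1}\theta_{k-1}$ for $1\le k\le m-1$. Summing over $k$ yields Zagier's identity
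$$Q_m(1-\theta_{m-1})=(1-q\sigma_1\theta_{m-1})\,Q_{m-1}\qquad(m\ge2).$$

By induction, $Q_m$ is invertible, and
$$\|Q_m^{-1}\|_1\le\prod_{k\ge1}\frac{1+q^k}{1-q^{k+1}},\qquad\|Q_m\|_1\le\frac1{1-q}.$$
The product of these two bounds is at most $L$. The same bounds hold for $R_{m-1,1}=w_mQ_mw_m$. Repeated use of (8) now shows that every $P_m$ is invertible, and hence so is every $P^{(s)}$.

For $s<n$, put $P^\circ=P_s\otimes P_1\otimes P_{n-s-1}$. By (8),
$$P^{(s)}=P^\circ\,(1\otimes R_{1,n-s-1}),\qquad P^{(s+1)}=P^\circ\,(R_{s,1}\otimes1).$$
Thus $(P^{(s)})^{-1}P^{(s+1)}$ and its inverse both have norm at most $L$. Telescoping from $s$ to $a$ proves the claim. ∎

### A.2 Proof of Claim 2.5

Write $\mu=\lambda^{1/4}$, and let $C_t$ denote constants that may also depend on $t$.

**Continuity.** By (6), the part of $G_q$ that shifts degrees by $\pm k$ has norm at most $C(1+k)^t\mu^k$ from $\|\cdot\|_{t+1}$ to $\|\cdot\|_t$. Summing over $k$ gives $\|G_qu\|_t\le C_t\|u\|_{t+1}$, uniformly in $q$.

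For $u\in\mathcal T$, the series over $k$ converges uniformly in $q$, and its terms are continuous in $q$. Hence $G_qu$ is continuous in $q$. Density and the uniform bound give joint continuity on $[-r,r]\times\mathcal S_0$.

**Uniqueness.** Skew-symmetry extends to $\mathcal S_0$, so every solution has constant norm in $\mathcal F_0$. Applying this to the difference of two solutions gives uniqueness.

**Existence.** Let $\Pi_N$ project onto degrees at most $N$. Let $u^N$ solve the finite-dimensional equation $\dot u=-\Pi_NG_q\Pi_Nu$ with the projected initial value. Put $\omega_n=(1+n)^t$ for $t\ge1$. By (6),
$$\frac d{dq}\|u^N\|_t^2=-2\sum_{n\ge0}\sum_{k\ge1}(\omega_{n+k}^2-\omega_n^2)\,\big\langle u^N_{n+k},G_{n+k,n}u^N_n\big\rangle.$$
The mean value theorem gives
$$n(\omega_{n+k}^2-\omega_n^2)\le2tk\,\omega_{n+k}^2\le2tk(1+k)^t\,\omega_n\omega_{n+k}.$$
Therefore, by (6) and Cauchy–Schwarz in $n$,
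$$\Big|\frac d{dq}\|u^N\|_t^2\Big|\le C_t\sum_{k\ge1}k(1+k)^t\mu^k\,\|u^N\|_t^2.$$

By Grönwall's inequality, $u^N$ is bounded in every norm $\|\cdot\|_t$, uniformly in $N$ and $q$. The bound on $G_q$ shows that $\dot u^N$ is bounded in the same way. Since each degree is finite-dimensional, bounded subsets of $\mathcal S_0$ are precompact. The Arzelà–Ascoli theorem gives a subsequence that converges uniformly in $\mathcal S_0$. Its limit satisfies the integral form of $\dot u=-G_qu$, and it is $C^1$ by joint continuity. ∎
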